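\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=2.5cm,bottom=2.7cm]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\wto}{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[WED Approach to Curvature Flows]{Weighted Energy-Dissipation Approach to Anisotropic and Doubly Nonlinear Curvature Flows in Arbitrary Codimension}
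\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the Weighted Energy-Dissipation principle for surfaces of any dimension and codimension, with anisotropic energy and nonlinear, state-dependent dissipation. The functionals are not lower semicontinuous. We show that their almost minimizers nevertheless converge, up to subsequences, to flows of integral varifolds satisfying a local energy-dissipation inequality. If the dissipation is quadratic or the energy is the area, the equation of motion holds almost everywhere. This yields global anisotropic Brakke flows in every codimension under the atomic condition, and Brakke flows with nonlinear mobility.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the motion of $k$-dimensional surfaces in $\R^d$, $1\le k<d$, under the law
\begin{equation}\label{eq:law}
\d_2\psi(P,v)=H .
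\end{equation}
In this relation, $P$ is the tangent plane, $v$ is the normal velocity, and $H$ is the mean curvature vector relative to the \emph{energy}
\[
E(T)=\int\Phi(P)\dd\|T\|
\]
of the surface $T$. The function $\psi$ is convex and of quadratic growth in $v$, and $\d_2\psi$ is its gradient in this variable. Thus \eqref{eq:law} is the gradient flow of $E$ for the \emph{dissipation} $\int\psi(P,v)\dd\|T\|$, which depends on the state both through the orientation $P$ and through the measure $\|T\|$. Mean curvature flow is the case $\Phi\equiv1$, $\psi=|v|^2/2$.

The \emph{Weighted Energy-Dissipation} (WED) functionals of this problem are
\begin{equation}\label{eq:WED}
W^\eps(S)=\int_0^\infty e^{-t/\eps}\int\big(\eps\psi(P,v)+\Phi(P)\big)\dd\|S(t)\|\dd t .
\end{equation}
They are defined on the class $K(T_0)$ of space-time integral currents $S$ issuing from a given cycle $T_0$. A fast surface can reduce its normal velocity by wrinkling \cite{MM,CKR}, so $W^\eps$ is not lower semicontinuous and its infimum may not be attained. We therefore consider arbitrary \emph{almost minimizers} $S_\eps\in K(T_0)$, in the sense that
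\begin{equation}\label{eq:almost}
W^\eps(S_\eps)\le\inf_{K(T_0)}W^\eps+\delta_\eps,\qquad \delta_\eps>0,\qquad \eps\log\delta_\eps\to-\infty .
\end{equation}
These always exist. Suppose that $\Phi$ satisfies the atomic condition of \cite{DDG}. Theorem \ref{thm:main} states that, in the \emph{causal limit} $\eps\to0$ and up to subsequences,
\begin{enumerate}[(i)]
\item the surfaces $S_\eps(t)$ converge to integral varifolds with $H\in L^2$,
\item the limiting current starts from $T_0$ and moves with the limiting velocity $v$,
\item a local energy-dissipation inequality of Brakke type holds,
\item the law \eqref{eq:law} holds almost everywhere if $\psi(P,\cdot)$ is quadratic or if $\Phi\equiv1$.
\end{enumerate}
No convergence of the energies and no regularity of $T_0$ is assumed. To our knowledge, this is the first construction of anisotropic Brakke flows in codimension larger than one, and the first construction of Brakke flows with nonlinear mobility from general data. When $\Phi$ is anisotropic and $\psi$ is nonquadratic at the same time, we obtain (i)--(iii) but do not prove (iv).

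Our starting point is the work of Akagi, Stefanelli, and Voso \cite{ASV}, who treated state-dependent dissipations for semilinear flows in Hilbert spaces. Our growth conditions on $\psi$ are modelled on theirs. Their proof rests on lower semicontinuity, on compactness in a fixed function space, and on the chain rule for the energy. All three are missing for \eqref{eq:law}, and each needs a replacement.

First, a random wrinkling shows that $S_\eps$ almost minimizes, among its deformations, a smooth functional of linear growth. This gives an Euler--Lagrange equation, with an error that is small in the dual of $C^1$. Second, compactness is obtained in time slabs of thickness $\sqrt\eps$, from a Michael--Simon inequality that tolerates such errors. Third, the chain rule is false for varifolds, whose mass may drop suddenly. We prove that its \emph{absolutely continuous part} survives as an inequality for integral varifolds (Theorem \ref{thm:chain}), and this suffices to identify the nonlinearity.

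Three results are closest to ours. Ilmanen \cite{Ilmanen} constructed Brakke flows \cite{Brakke} in every codimension by minimizing a weighted space-time area. His minimizers are translating solutions of mean curvature flow, to which the isotropic compactness theory applies. Antonini, De Rosa, Morini, and Stuvard \cite{ADMS} have recently extended elliptic regularization to anisotropic flows of boundaries. In that codimension-one setting they need less smoothness than we do, and they obtain unit density for non-fattening data. \v Ce\v s\'ik, Kampschulte, and Rindler \cite{CKR} apply the WED principle to integral currents of any dimension, with power-law dissipations and general energies. They relax the problem to a class of Young measures and construct solutions of an energy-dissipation inequality there. For the energies and dissipations considered here, Theorem \ref{thm:main} shows that no relaxation is needed and that no oscillation of tangent planes survives the causal limit.

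As for the wider literature, the abstract WED theory was developed in \cite{MO} for rate-independent systems, in \cite{MS} for gradient flows, in \cite{AS} for doubly nonlinear equations, and in \cite{RSSS,GQ} for metric spaces. Thin-film equations are studied in \cite{MP}. The hyperbolic counterpart goes back to De Giorgi \cite{DG} and Serra and Tilli \cite{ST}. Weak flows of mean-convex hypersurfaces with nonlinear speeds were constructed by level-set methods in \cite{Schulze}.

Anisotropic Michael--Simon inequalities in all dimensions are due to Firester and Tsiamis \cite{FT} and, under the natural rank condition, to De Philippis, Gennaioli, Pigati, and Rindler \cite{DGPR}. The use of heat flow and entropy for such questions originates in \cite{GR,DGPR}. We claim no priority for the inequality or for this method, but we include a full proof of the variant that we need.

Section \ref{sec:main} contains the assumptions and the statement of the main result. The Euler--Lagrange equation and the a priori estimates are derived in Section \ref{sec:EL}, and the causal limit is taken in Section \ref{sec:limit}. Section \ref{sec:appl} gives applications. The Michael--Simon inequality is proved in the Appendix.

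\section{Main result}\label{sec:main}

\subsection{Notation}

We refer to \cite{Federer} for currents and to \cite{Simon} for varifolds. Planes are identified with the orthogonal projections onto them, $G=G(d,k)$ is the Grassmannian, and $P^\perp=I-P$. The Jacobian of a linear map $M$ on a plane $P$ is $\Jac_P(M)$. We write $(\nabla X)_{ab}=\partial_bX_a$ and $\|X\|_{C^1}=\|X\|_\infty+\|\nabla X\|_\infty$. Divergences of matrices are taken row by row. The varifold of an integer rectifiable current $T$ is $\var(T)$.

For $\Phi\in C^2(G)$, the \emph{stress} $B(P)\in\R^{d\times d}$ is defined by
\begin{equation}\label{eq:B}
B(P):M=\frac{\d}{\d s}\Big|_{s=0}\Jac_P(I+sM)\,\Phi\big((I+sM)P\big).
\end{equation}
It follows that
\begin{equation}\label{eq:Bprop}
B(P)P^\perp=0,\qquad B(P):M=\Phi(P)\tr(MP)\ \text{ if the range of $M$ lies in $P$}.
\end{equation}
If $\Phi\equiv1$, then $B(P)=P$. A $k$-varifold $V$ has \emph{$\Phi$-mean curvature} $H$ if
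\[
\int B(P):\nabla X\dd V=-\int H\cdot X\dd\|V\|\qquad\forall X\in C^1_c(\R^d;\R^d).
\]

We fix an integer rectifiable $k$-current $T_0$ in $\R^d$ with finite mass and $\partial T_0=0$. The class $K(T_0)$ consists of the integer rectifiable $(k+1)$-currents $S$ in $\R^{d+1}$ that are supported in $\R^d\times[0,\infty)$, have finite mass in every slab $\R^d\times[0,t]$, and have boundary $T_0\times\{0\}$. The time slices $S(t)$ are oriented so that $T_0\times\{0\}-S(t)\times\{t\}$ bounds the part of $S$ below time $t$.

A $(k+1)$-plane is \emph{horizontal} if it lies in $\R^d\times\{0\}$. Any other one can be written uniquely as
\[
P\oplus\R(v,1),\qquad P\in G,\quad Pv=0 .
\]
If $\|S\|$-almost no tangent plane of $S$ is horizontal, this defines the tangent plane $P$ and the \emph{normal velocity} $v$ of the slices. The coarea formula then gives
\begin{equation}\label{eq:coarea}
\|S\|=\sqrt{1+|v|^2}\;\|S(t)\|\otimes\d t ,
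\end{equation}
and $W^\eps(S)$ is given by \eqref{eq:WED}. In all other cases we set $W^\eps(S)=\infty$. The constant trajectory shows that $\inf W^\eps\le\eps E(T_0)$.

\subsection{Preliminaries}

Three known facts will be used.

\begin{lemma}[Tangency]\label{lem:tan}
Let $\mu$ be a Radon measure on an open subset of $\R^n$, let $Z\in L^1_{\rm loc}(\mu;\R^n)$, and suppose that $\Div(Z\mu)$ is a Radon measure. If $M$ is a $C^1$ submanifold, then $Z$ is tangent to $M$ at $\mu$-a.e.\ point of $M$.
\end{lemma}

\begin{proof}
Let $g\in C^1$, $\zeta\in C^1_c$, and $b\in C^1_c(\R)$ with $b'(0)=1$. Testing with $\zeta\,r\,b(g/r)$ and letting $r\to0$ gives $\int_{\{g=0\}}\zeta\,Z\cdot\nabla g\dd\mu=0$. Apply this to local defining functions of $M$.
\end{proof}

\begin{lemma}[Rectifiability, {\cite[Thm.~1.5 and Sec.~3]{ADHR}}]\label{lem:ADHR}
Let $A$ be a matrix-valued Radon measure on an open subset of $\R^n$ whose divergence is a Radon measure. Suppose that, $|A|$-a.e., the matrix $\d A/\d|A|$ has rank at least $m$ and the upper $m$-density of $|A|$ is positive. Then $|A|\ll\HH^m\res M$ for a countably $m$-rectifiable set $M$.
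\end{lemma}

\begin{lemma}[Quadratic decay, {\cite[Thm.~1]{Menne}, \cite[Thm.~3.1]{Schatzle}}]\label{lem:Menne}
Let $V$ be an integral $k$-varifold in $\R^d$ with ordinary mean curvature in $L^2_{\rm loc}(\|V\|)$. For $\|V\|$-a.e.\ $x_0$, with tangent plane $P_0$,
\[
\int_{B_\rho(x_0)}\big(|P_0^\perp(x-x_0)|^2+\rho^2|P-P_0|^2\big)\dd V(x,P)=O(\rho^{k+4})\qquad\text{as }\rho\to0.
\]
\end{lemma}

\subsection{Assumptions}

\begin{itemize}
\item[\textbf{(A1)}] $\Phi\in C^2(G;(0,\infty))$ satisfies the \emph{atomic condition}: for every probability measure $\pi$ on $G$, the kernel of $\int B\dd\pi$ has dimension at most $d-k$, with equality only if $\pi$ is a Dirac mass.
\item[\textbf{(A2)}] $\psi\in C^2(G\times\R^d)$ is convex in the second variable, $\psi(P,v)=\psi(P,P^\perp v)$, and $\psi(P,0)=0$. There are $c_1,c_2>0$ such that
\[
\psi(P,v)\ge c_1|P^\perp v|^2,\qquad |\d_1^a\d_2^b\psi(P,v)|\le c_2(1+|v|)^{2-b}\quad\text{for }a+b\le2 .
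\]
\end{itemize}

The atomic condition is necessary and sufficient for Allard's rectifiability theorem to hold for $\Phi$ \cite{DDG}. It is satisfied by strictly convex norms if $k=1$ or $k=d-1$ \cite{DDG}, and by a $C^2$ neighbourhood of the area for all $k$ and $d$ \cite{DT}.

By (A2), the vector $\d_2\psi(P,v)$ is normal to $P$, and for normal $v$
\begin{equation}\label{eq:psi}
c_1|v|^2\le\psi(P,v)\le v\cdot\d_2\psi(P,v),\qquad|\d_2\psi(P,v)|\le c_2|v| .
\end{equation}
We denote by $\psi^*(P,\cdot)$ the convex conjugate of $\psi(P,\cdot)$.

\subsection{Main result}

\begin{theorem}[WED approach]\label{thm:main}
Assume {\rm(A1)--(A2)} and let $S_\eps$ satisfy \eqref{eq:almost}. Every sequence $\eps\to0$ has a subsequence along which
\[
S_\eps\to S\ \text{ as currents},\qquad \var(S_\eps(t))\otimes\d t\wto V_t\otimes\d t .
\]
Set $\mu_t=\|V_t\|$ and $\mu=\mu_t\otimes\d t$. There are $v,H\in L^2(\mu;\R^d)$ with the following properties.
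\begin{enumerate}[{\rm(i)}]
\item For a.e.\ $t>0$, $V_t$ is an integral $k$-varifold with $\Phi$-mean curvature $H(\cdot,t)$. Its tangent plane $P=P(x,t)$ satisfies $Pv=PH=0$.
\item $S\in K(T_0)$, $\|S\|\ll\mu$, and $\|S(t)\|\le\mu_t$ for a.e.\ $t$. The tangent plane of $S$ equals $P\oplus\R(v,1)$ at $\|S\|$-a.e.\ point.
\item For all nonnegative $\zeta\in C^1_c(\R^d\times(0,\infty))$,
\begin{equation}\label{eq:local}
\int\zeta\big(\psi(P,v)+\psi^*(P,H)\big)\dd\mu\le\int\Big(\Phi(P)\partial_t\zeta+\nabla\zeta\cdot\big(\Phi(P)v-B(P)^Tv\big)\Big)\dd\mu .
\end{equation}
For a.e.\ $t>0$,
\begin{equation}\label{eq:global}
\int\Phi(P)\dd\mu_t+\int_0^t\!\!\int\big(\psi(P,v)+\psi^*(P,H)\big)\dd\mu_s\dd s\le E(T_0).
\end{equation}
\item If $\psi(P,\cdot)$ is a quadratic form for every $P$, or if $\Phi\equiv1$, then
\[
\d_2\psi(P,v)=H\qquad\mu\text{-a.e.}
\]
\end{enumerate}
\end{theorem}

In case (iv) one has $\psi+\psi^*=v\cdot H$, and \eqref{eq:local} is Brakke's inequality for \eqref{eq:law}. Smooth solutions satisfy it with equality. By (ii), \eqref{eq:coarea}, and \eqref{eq:global}, the mass of $S$ between the times $s<t$ is at most $C(t-s+\sqrt{t-s})$. Hence $S(t)$ is continuous in the flat norm and attains $T_0$, and the flow cannot vanish at once. As in \cite{Ilmanen}, the inequality $\|S(t)\|\le\mu_t$ is not claimed to be an equality.

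Below, $c$ and $C$ are positive constants that do not depend on $\eps$, and $\eps$ is assumed to be small.

\section{The Euler--Lagrange problem}\label{sec:EL}

We replace $W^\eps$ by a truncated functional (Subsection \ref{sec:trunc}), compute the first variation of the latter (Subsection \ref{sec:first}), and deduce estimates (Subsection \ref{sec:apriori}).

\subsection{The truncated functional}\label{sec:trunc}

Let $h=\sqrt\eps$ and $\ee=(0,\dots,0,1)\in\R^{d+1}$. We denote by $\hat S$ the image of $S$ under the map $(x,t)\mapsto(x,z)=(x,t/h)$. Functions and measures are carried from one set of variables to the other without change of name. For fields $Y$ with values in $\R^{d+1}$, the symbols $\nabla Y$ and $\|Y\|_{C^1}$ always refer to $(x,z)$.

The tangent plane of $\hat S$ is $L=P\oplus\R(u,1)$ with $u=hv$. Putting $J=\sqrt{1+|u|^2}=1/|L\ee|$, we have
\[
\|S(t)\|\otimes\d t=hJ^{-1}\|\hat S\|,\qquad W^\eps(S)=h\int e^{-z/h}F^0(L)\dd\|\hat S\| ,
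\]
where
\[
F^0(L)=J^{-1}\big(\Phi(P)+\psi_\eps(P,u)\big),\qquad\psi_\eps(P,u)=\eps\psi(P,u/h),
\]
and $F^0=\infty$ on horizontal planes. Assumption (A2) gives
\begin{equation}\label{eq:F0}
c/|L\ee|\le F^0(L)\le C/|L\ee|,\qquad|\d_1^a\d_2^b\psi_\eps|\le C(h+|u|)^{2-b}.
\end{equation}

Let $\Lambda$ be a large constant, independent of $\eps$, such that $F^0<\Lambda$ for $|u|\le1$. Fix a smooth, concave, nondecreasing function $g$ with $g(s)=s$ for $s\le\Lambda$ and $g$ constant on $[2\Lambda,\infty]$. Define
\[
F=g(F^0),\qquad \widetilde W(R)=h\int e^{-z/h}F(L)\dd\|R\| .
\]
By \eqref{eq:F0}, $F$ is constant in a fixed neighbourhood of the horizontal planes. Moreover, $c\le F\le F^0$, and $F$ is bounded in $C^2(G(d+1,k+1))$ uniformly in $\eps$.

\begin{lemma}[Wrinkling]\label{lem:wrinkle}
If $\Lambda$ is large enough, then
\[
\widetilde W(\hat S_\eps)\le\widetilde W(\Psi_\#\hat S_\eps)+\delta_\eps
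\]
for every bi-Lipschitz $C^1$ diffeomorphism $\Psi$ of $\R^{d+1}$ that equals the identity for $z$ outside a compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
For $q\in\R^{d+1}$ with $|q|\le1/3$, set $M_q=I+\ee\otimes q$ and $\phi(L,q)=\Jac_L(M_q)F^0(M_qL)$. By \eqref{eq:F0},
\[
\phi(L,q)\le C/|L(\ee+q)| .
\]
If $|L\ee|\ge1/2$, the right-hand side is bounded. If $|L\ee|<1/2$, the map $\R^d\ni\beta\mapsto L(\beta,0)\in L$ has $k+1\ge2$ singular values, all of them at least $\sqrt3/2$. In that case, for $y\in L$ and $0<r\le1$,
\begin{equation}\label{eq:average}
\int_{|\beta|\le1/4}\frac{\d\beta}{|y+rL(\beta,0)|}\le\frac{C}{\max\{|y|,r\}},
\end{equation}
and for fixed $r$ the integrands are bounded in $L^{3/2}$.

Let $(\beta,\beta')$ be uniformly distributed in the ball of radius $1/4$ of $\R^d\times\R^d$, and put
\[
F_r(L)=\mathbb E\,\phi\big(L,r(\beta,0)\big).
\]
Then $F_r\le C_0\min\{F^0,1/r\}$ with $C_0$ independent of $\eps$. Furthermore, $F_r(L)$ is continuous in $r\in(0,1]$, and $F_r(L)\to F^0(L)$ as $r\to0$ if $L$ is not horizontal. We require $\Lambda\ge C_0$.

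Let $R=\Psi_\#\hat S_\eps$. Choose $Z=\R^d\times(z_1,z_2)$, with $z_1>0$, such that $\Psi$ is the identity near the complement $Z^c$. Take $\eta_0=\eta_0(z)\in C^\infty_c((0,\infty);[0,1])$ equal to $1$ on $[z_1,z_2]$, and take $\eta_1\in C_c^\infty(Z;[0,1])$. Set
\[
\eta=r\eta_0+(1-r)\eta_1,\qquad w(x)=\sum_{l=1}^d(a_l\sin x_l+a_l'\cos x_l),
\]
where $(a,a')$ is uniformly distributed in the same ball. For large $j$, the map
\[
\Psi_j(x,z)=\big(x,\,z+j^{-1}\eta(x,z)\,w(jx)\big)
\]
is a diffeomorphism, and $(\Psi_j)_\#R$ is admissible. At a given point, a rotation of $(a,a')$ produces a uniformly distributed pair $(\beta,\beta')$ with $(\nabla w)(jx)=\beta$ and $w(jx)=\sum_l\beta_l'$. In these terms,
\[
\nabla\Psi_j=M_q,\qquad q=\eta\,(\beta,0)+j^{-1}\Big(\sum_l\beta'_l\Big)\nabla\eta .
\]

We integrate first in $\beta$ and use \eqref{eq:average}. In $Z$ we have $\eta\ge r$, so that $\mathbb E\,\phi(L,q)\le C/r$. In $Z^c$ the vector $\nabla\eta$ is parallel to $\ee$, so that $\mathbb E\,\phi(L,q)\le CF^0(L)$. This bound is integrable, since $R=\hat S_\eps$ in $Z^c$. By uniform integrability, $\mathbb E\,\phi(L,q)\to F_\eta(L)$ as $j\to\infty$, with $F_0:=F^0$. The expected cost of $(\Psi_j)_\#R$ is at least $\inf W^\eps$, so dominated convergence yields
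\[
\inf W^\eps\le h\int e^{-z/h}F_\eta(L)\dd\|R\| .
\]

Now let $\eta_1$ tend $\|R\|$-a.e.\ to the indicator function of $\Sigma=Z\cap\{F^0(L)>\Lambda\}$, and then let $r\to0$. On $\Sigma$ the integrand becomes $F_1\le\Lambda\le F$. Outside $\Sigma$ it tends to $F^0$ with the integrable bound $C_0F^0$, and $F^0=F$ on $Z\setminus\Sigma$. Hence
\[
\inf W^\eps\le\widetilde W(R\res Z)+h\int_{Z^c}e^{-z/h}F^0\dd\|\hat S_\eps\| .
\]
Comparing with \eqref{eq:almost} and using $F\le F^0$, we get $\widetilde W(\hat S_\eps\res Z)\le\widetilde W(R\res Z)+\delta_\eps$. The two currents agree in $Z^c$, and the lemma follows.
\end{proof}

\subsection{First variation}\label{sec:first}

Let $\TT(L)$ be the stress of $F$, defined as in \eqref{eq:B}. It is bounded and Lipschitz continuous in $L$, uniformly in $\eps$. Write $f(P,u)=JF$, and let $p\in P^\perp$ be the gradient of $f$ with respect to $u$. With $s=F^0$,
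\[
p=\big(g(s)-sg'(s)\big)\,u/J+g'(s)\,\d_2\psi_\eps(P,u).
\]
Both coefficients are nonnegative and bounded, their sum is bounded away from zero, and $g'(s)=0$ for large $J$. Thus \eqref{eq:psi} gives
\begin{equation}\label{eq:p}
u\cdot p\ge c|u|^2/J,\qquad|p|\le C|u|/J,\qquad p=h\,\d_2\psi(P,v)\ \text{ if }|u|\le1 .
\end{equation}

\begin{lemma}[Stress]\label{lem:stress}
On all nonhorizontal planes, $J\TT\ee=(p,f-u\cdot p)$. If $|u|\le1$, then
\begin{align}
J\TT&=\BB(P)+O(|u|),\qquad\text{where }\BB(P):=\diag\big(B(P),\Phi(P)\big),\label{eq:T1}\\
J\TT:\big(\ee\otimes(\beta,0)\big)&=\beta\cdot(\Phi u-B^Tu)+O(\eps+|u|^2)\qquad\text{for }|\beta|\le1 .\label{eq:T2}
\end{align}
\end{lemma}

\begin{proof}
The function $f$ is the cost per unit slice area and unit height $z$. The map $I+s(X,\zeta)\otimes\ee$ fixes $P$ and changes this cost into
\[
(1+s\zeta)\,f\Big(P,\frac{u+sP^\perp X}{1+s\zeta}\Big).
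\]
Differentiation at $s=0$ gives the first claim.

To first order in $s$, the map $I+s\,\ee\otimes(\beta,0)$ multiplies heights by $1+s\beta\cdot u$, acts on the slices as $I-su\otimes\beta$, and changes $u$ by $O(s|u|^2)$. The term $\Phi$ therefore contributes $\Phi\,\beta\cdot u-B:(u\otimes\beta)$ to the derivative. By \eqref{eq:F0}, the term $\psi_\eps$ contributes $O(|u|(h+|u|)^2)$. This proves \eqref{eq:T2}.

At $u=0$, these two computations and \eqref{eq:B} show that $\TT=\BB(P)$. Lipschitz continuity then gives \eqref{eq:T1}.
\end{proof}

From now on $P$, $u$, and $v_\eps=u/h$ refer to $S_\eps$, and we set
\[
\lambda_\eps=\|S_\eps(t)\|\otimes\d t,\qquad D_\eps=\eps^{-1}(u\cdot p)\,\lambda_\eps .
\]

\begin{lemma}[Euler--Lagrange equation]\label{lem:EL}
Let $Y\in C^1(\R^{d+1};\R^{d+1})$ have finite $C^1$ norm and vanish for $z$ outside a compact subset of $(0,\infty)$. Then
\begin{equation}\label{eq:EL}
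\Big|\int\big(J\TT:\nabla Y+h^{-1}(p,-u\cdot p)\cdot Y\big)\dd\lambda_\eps\Big|\le C\sqrt{\delta_\eps}\,\|e^{z/h}Y\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|Y\|_{C^1}\le1$ and $|s|\le h/2$. The second derivative of $s\mapsto\widetilde W((\mathrm{id}+sY)_\#\hat S_\eps)$ is bounded by $C\eps^{-1}\widetilde W(\hat S_\eps)\le C$. Lemma \ref{lem:wrinkle} with $s=\pm\sqrt{\delta_\eps}$ then shows that the first derivative at $0$ is $O(\sqrt{\delta_\eps})$. By linearity, for every $Y$ as in the statement,
\begin{equation}\label{eq:EL0}
\Big|\int e^{-z/h}\big(J\TT:\nabla Y-h^{-1}f\,Y\cdot\ee\big)\dd\lambda_\eps\Big|\le C\sqrt{\delta_\eps}\,\|Y\|_{C^1}.
\end{equation}
Replace $Y$ by $e^{z/h}Y$ and use the formula for $J\TT\ee$.
\end{proof}

By \eqref{eq:almost}, $\sqrt{\delta_\eps}\,e^{\tau/\eps}$ tends to zero faster than any power of $\eps$, for each fixed $\tau$. The right-hand side of \eqref{eq:EL} is therefore negligible in all the tests below.

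\subsection{A priori estimates}\label{sec:apriori}

For $\tau\ge0$, we choose $Y=h^{-1}\zeta(t)\ee$ in \eqref{eq:EL}, with
\[
\zeta(t)=e^{-t/\eps}\big(e^{\min\{t,\tau\}/\eps}-1\big).
\]
The field $e^{z/h}Y$ is bounded, Lipschitz continuous, and zero at $z=0$. The choice is thus justified by approximation and dominated convergence in \eqref{eq:EL0}. We obtain
\[
\int(\zeta+\eps\zeta')\dd D_\eps=\int\zeta'f\dd\lambda_\eps+o(1).
\]
Since $\zeta+\eps\zeta'$ is the indicator function of $(0,\tau)$, this reads
\begin{equation}\label{eq:energy}
D_\eps(\{t<\tau\})+\frac1\eps\int_{\{t>\tau\}}e^{-(t-\tau)/\eps}f\dd\lambda_\eps=\frac{\widetilde W(\hat S_\eps)}\eps+o(1)\le E(T_0)+o(1),
\end{equation}
locally uniformly in $\tau$. This is a version of the inner-variation identity of \cite{Ilmanen,RSSS}.

Recall that $f\ge cJ$. On bounded time intervals, \eqref{eq:energy} implies
\begin{equation}\label{eq:bounds}
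\int_{\{t_1<t<t_2\}}J\dd\lambda_\eps\le C(t_2-t_1+\eps),\qquad D_\eps(\{t<t_2\})\le C .
\end{equation}
We call $\{|u|\le1\}$ the \emph{slow set} and its complement the \emph{fast set}. By \eqref{eq:p},
\begin{equation}\label{eq:fast}
|v_\eps|^2\lambda_\eps\le CD_\eps\ \text{ on the slow set},\qquad J\lambda_\eps\le C\eps D_\eps\ \text{ on the fast set}.
\end{equation}
In particular, $h^{-1}J\lambda_\eps$ and $\|S_\eps\|$ give mass $O(h)$ to the fast set, on bounded time intervals.

\section{The causal limit $\eps\to0$}\label{sec:limit}

In this section we prove Theorem \ref{thm:main}. Subsequences are not relabeled.

\subsection{Passage to the limit}

Let $\bar\lambda_\eps$ be the restriction of $\lambda_\eps$ to the slow set, regarded as a measure in the variables $(x,t,P)$. By \eqref{eq:bounds}--\eqref{eq:fast}, the fields $v_\eps$ and $\xi_\eps=\d_2\psi(P,v_\eps)$ are bounded in $L^2(\bar\lambda_\eps)$ on bounded time intervals. We may therefore assume that
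\[
\bar\lambda_\eps\wto V=V_t\otimes\d t,\qquad v_\eps\bar\lambda_\eps\wto vV,\qquad\xi_\eps\bar\lambda_\eps\wto HV,\qquad D_\eps\wto D .
\]
For the moment, $v,H\in L^2_{\rm loc}(V)$ are functions of $(x,t,P)$. They satisfy $Pv=PH=0$. As the fast set is negligible, also $\var(S_\eps(t))\otimes\d t\wto V$.

We test \eqref{eq:EL} with $Y=(X(x,t),0)$ and with $Y=h^{-1}\zeta(x,t)\ee$, where $X$ and $\zeta$ are of class $C^1_c$ in $\R^d\times(0,\infty)$. Except for the term $\int\zeta\dd D_\eps$, the fast set contributes $O(h)$. On the slow set we use \eqref{eq:p} and Lemma \ref{lem:stress}, whose error terms contribute $O(h)\int(1+|v_\eps|^2)\dd\bar\lambda_\eps$. In the limit,
\begin{gather}
\int\big(B(P):\nabla X+H\cdot X\big)\dd V=0,\label{eq:force}\\
\int\big(\Phi\,\partial_t\zeta+\nabla\zeta\cdot(\Phi v-B^Tv)\big)\dd V=\int\zeta\dd D .\label{eq:balance}
\end{gather}
By separability, \eqref{eq:force} holds for a.e.\ $t$ with $V_t$ in place of $V$.

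On the slow set, the density of $D_\eps$ is $v_\eps\cdot\xi_\eps=\psi(P,v_\eps)+\psi^*(P,\xi_\eps)$. For bounded continuous fields $w,w'$ of the variables $(x,t,P)$, this is at least
\[
\psi(P,w)+\d_2\psi(P,w)\cdot(v_\eps-w)+\xi_\eps\cdot w'-\psi(P,w').
\]
We pass to the limit and then optimize in $w$ and $w'$, using their density in $L^2_{\rm loc}(V)$. This gives
\begin{equation}\label{eq:lsc}
\int\zeta\dd D\ge\int\zeta\big(\psi(P,v)+\psi^*(P,H)\big)\dd V\qquad\text{for }\zeta\ge0 .
\end{equation}

Finally, we integrate \eqref{eq:energy} over $\tau\in(t_1,t_2)$. The second term becomes at least the integral of $(1-e^{-(t-t_1)/\eps})\Phi$ over $\{t_1<t<t_2\}$ with respect to $\bar\lambda_\eps$. Since $t_1$ and $t_2$ are arbitrary, we conclude that
\begin{equation}\label{eq:glob}
\int\Phi\dd V_t+D\big(\R^d\times(0,t)\big)\le E(T_0)\qquad\text{for a.e. }t>0 .
\end{equation}

\subsection{Integrality}

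We first record how (A1) is used. A plane of the form $P\oplus\R\ee$ is called \emph{vertical}.

\begin{lemma}\label{lem:rect}
Let $U$ be a $k$-varifold in $\R^d$ such that $X\mapsto\int B:\nabla X\dd U$ is a Radon measure. If $\|U\|$ has positive upper $k$-density $\|U\|$-a.e., then $U$ is a rectifiable varifold. The same is true, with $\BB$ and $k+1$ in place of $B$ and $k$, for varifolds concentrated on vertical planes in an open subset of $\R^{d+1}$.
\end{lemma}

\begin{proof}
Disintegrate $U=\|U\|\otimes\pi_x$ and set $A(x)=\int B\dd\pi_x$. By (A1), $A(x)$ has rank at least $k$, and $c\le|A(x)|\le C$. Lemma \ref{lem:ADHR} shows that $\|U\|$ is a rectifiable measure. By Lemma \ref{lem:tan}, $A(x)$ vanishes on its normal space. Then (A1) gives $\pi_x=\delta_P$ for some $P$, and $P^\perp=\ker A(x)$ is the normal space. The argument for $\BB$ is the same, because $\Phi>0$.
\end{proof}

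\begin{proposition}[Closure]\label{prop:closure}
Let $U_j\wto U$ be integral $(k+1)$-varifolds of bounded mass in $\Omega=\R^d\times(0,1)$. Suppose that their planes $P\oplus\R(u,1)$ satisfy $|u|\le1$ and $\int|u|\dd U_j\to0$. Suppose also that
\begin{equation}\label{eq:closure}
\Big|\int\BB(P):\nabla Y\dd U_j\Big|\le\int|Y|\dd\alpha_j+\sigma_j\|Y\|_{C^1}\qquad\forall Y\in C^1_c(\Omega;\R^{d+1}),
\end{equation}
where the measures $\alpha_j$ have bounded mass and $\sigma_j\to0$. Then $U$ is integral.
\end{proposition}

\begin{proof}
Put $m=k+1$ and $\nu=\|U\|$, and assume $\alpha_j\wto\alpha$. The varifold $U$ is concentrated on vertical planes and satisfies \eqref{eq:closure} with $\alpha$ and without the last term.

\smallskip
$\bullet$ \emph{Step 1: Rectifiability.} At $\nu$-a.e.\ point, the balls centred there have two properties. First, $\alpha(\bar B_{2r})\le C\nu(\bar B_{2r})$ for small $r$, with $C$ depending on the point. Second, $\nu(B_{3r})\le3^{d+2}\nu(B_r)$ along a sequence $r\to0$. Indeed, otherwise $\nu(B_r)=O(r^{d+2})$, which happens only on a $\nu$-null set.

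Let $\zeta$ be a cutoff function between $B_r$ and $B_{2r}$. By (A1), all matrices in the convex hull of $\{\BB(P):P\in G\}$ have rank at least $m$. We apply Theorem \ref{thm:MS} to $\zeta\|U_j\|$, which is carried by a set of $\HH^m$ measure at most $\|U_j\|(B_{2r})$. Using \eqref{eq:closure} for $\zeta Y$ and letting $j\to\infty$, we find
\[
\nu(B_r)\le C\,\nu(\bar B_{2r})^{1/m}\big(\alpha(\bar B_{2r})+r^{-1}\nu(\bar B_{2r})\big).
\]
Hence $\nu(\bar B_{2r})\ge cr^m$ along the above sequence. By Lemma \ref{lem:rect}, $U$ is rectifiable.

\smallskip
$\bullet$ \emph{Step 2: The density is an integer.} We follow Allard's constancy argument \cite{Allard}; see also \cite{DeRosa}. At $\nu$-a.e.\ point, the blow-ups of $U$ converge to a vertical plane $L=P_0\oplus\R\ee$ with some multiplicity $\theta>0$, and $\alpha(\bar B_r)=O(r^m)$. A diagonal argument gives rescaled integral varifolds $U_j'$ that converge to this plane with multiplicity $\theta$ and satisfy
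\[
\Big|\int\BB(P):\nabla Y\dd U'_j\Big|\le o(1)\|Y\|_{C^1}\qquad\forall Y\in C^1_c(B_3;\R^{d+1}).
\]
The planes of $U_j'$ converge to $L$ in the mean. We may thus replace $\BB(P)$ by $\BB(P_0)$, and insert the Jacobian of the projection onto $L$.

Let $\zeta\in C^1_c(B_3;[0,1])$ equal $1$ on $B_2$. With $\theta_j$ the multiplicity of $U_j'$, define
\[
n_j(y')=\sum_{Ly=y'}\theta_j(y)\zeta(y),\qquad y'\in L .
\]
Then $n_j\to\theta\zeta|_L$ in distributions. Choose $Y(y)=\zeta(y)Y'(Ly)$ with $Y':L\to L$. By \eqref{eq:Bprop} and the area formula,
\[
\Big|\int_Ln_j\Div Y'\Big|\le C\|Y'\|_\infty+o(1)\|\nabla Y'\|_\infty .
\]
By the Hahn--Banach theorem, $\nabla n_j=b_j+\Div X_j$ for measures $b_j$, $X_j$ supported in a fixed ball, with $b_j$ bounded and $X_j\to0$ in mass. After a mollification that changes $n_j$ by $o(1)$ in $L^1$, all three objects are smooth, and
\[
n_j=\Delta^{-1}\Div b_j+\Delta^{-1}\Div\Div X_j .
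\]
The first term is precompact in $L^1_{\rm loc}$. The second tends to zero in distributions and, by the Calder\'on--Zygmund weak-type estimate, in measure. Consequently $n_j\to\theta$ in measure on $L\cap B_1$.

On this disc, the original function $n_j$ is an integer except on the projection of the part of $U'_j$ lying in $\operatorname{spt}\zeta$ at distance at least $1$ from $L$. The measure of this projection tends to zero. Hence $\theta$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}.(i)} and {\rm(iii)}]
Let $E_t$ be the spatial marginal of $\Phi V_t$, and let $\omega_\eps$ be the time marginal of $J\lambda_\eps+D_\eps$. For $\varphi\in C^\infty_c(\R^d)$ and $b\in C^\infty_c(0,1)$, consider the slab averages
\[
q_\eps(t)=\int\varphi(x)\,\frac1h\,b\Big(\frac{t'-t}h\Big)\,(f-u\cdot p)\dd\lambda_\eps(x,t').
\]
They converge to $E_t(\varphi)\int b$ in distributions on $(0,\infty)$. Test \eqref{eq:EL} with $Y=h^{-2}\varphi(x)b((t'-t)/h)\ee$ and use \eqref{eq:T2} and \eqref{eq:fast}. This gives
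\[
|q_\eps'(t)|\le Ch^{-1}\omega_\eps\big((t,t+h)\big)+o(1),
\]
locally uniformly in $t$. Thus $q_\eps$ is bounded in $W^{1,1}_{\rm loc}$. Along a subsequence, $q_\eps(t)\to E_t(\varphi)\int b$ for a.e.\ $t$ and for all $\varphi$, $b$ in countable dense sets.

By Fatou's lemma, for a.e.\ $t$ there is a further subsequence along which $h^{-1}\omega_\eps((t,t+h))$ is bounded. Fix such a time $t$. Let $U_\eps$ be the integral varifold of the slow part of $\hat S_\eps$ in the slab $t/h<z<t/h+1$, translated to $\Omega$. By \eqref{eq:fast},
\[
\int(1+|v_\eps|^2)\dd U_\eps\le C,
\]
and the fast part of $\hat S_\eps$ has mass $O(\eps)$ in this slab. We divide \eqref{eq:EL} by $h$ and use \eqref{eq:p} and \eqref{eq:T1}. This yields \eqref{eq:closure} with $\alpha_\eps=C|v_\eps|\,\|U_\eps\|$. By Proposition \ref{prop:closure}, a subsequence of $U_\eps$ converges to an integral varifold $U$. The convergence of $q_\eps(t)$ shows that
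\begin{equation}\label{eq:product}
\Phi(P)\,\|U\|=E_t\otimes\d z .
\end{equation}

It follows that $E_t$, and hence $\mu_t$, has positive upper $k$-density a.e. By \eqref{eq:force} and Lemma \ref{lem:rect}, $V_t$ is rectifiable. Then \eqref{eq:product} shows that $U$ is the product of $V_t$ and $(0,1)$, so $V_t$ is integral. In particular, $P$, $v$, and $H$ are functions of $(x,t)$, and \eqref{eq:force} gives (i).

Part (iii) follows from \eqref{eq:balance}--\eqref{eq:glob}. Since $\psi(P,v)\ge c|v|^2$ and $\psi^*(P,H)\ge c|H|^2$, we also get $v,H\in L^2(\mu)$.
\end{proof}

\subsection{Motion of the limiting current}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}.(ii)}]
By \eqref{eq:coarea} and \eqref{eq:bounds}--\eqref{eq:fast}, the currents $S_\eps$ have bounded mass in every slab. The Federer--Fleming compactness theorem gives $S_\eps\to S\in K(T_0)$. Up to a measure of vanishing mass, $\|S_\eps\|$ has a density that is bounded in $L^2(\bar\lambda_\eps)$. Hence $\|S\|\ll\mu$. By lower semicontinuity of mass, $\|S(t)\|\otimes\d t=\|S\res\d t\|\le\mu$.

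The velocity is identified as for the $L^2$-flows of \cite{MR}. By \eqref{eq:force} and \eqref{eq:balance}, the rows of $(B,0)\mu$ and the vector measure $(\Phi v-B^Tv,\Phi)\mu$ have space-time divergences that are Radon measures. By Lemma \ref{lem:tan}, these vectors are tangent to $S$ at $\|S\|$-a.e.\ point. The rows of $B$ span $P$, by \eqref{eq:Bprop} and (A1). The tangent plane of $S$ thus contains $P\times\{0\}$, and therefore also $(v,1)$.
\end{proof}

\subsection{Chain rule}

Along a smooth motion with normal velocity $v$, the area measure satisfies $\partial_t\mu+\Div(v\mu)=-(v\cdot H)\mu$. The next result says that any further loss of area by integral varifolds is singular with respect to $\mu$. No relation between $v$ and $H$ is assumed.

\begin{theorem}[Chain rule]\label{thm:chain}
Let $\mu=\mu_t\otimes\d t$ be a Radon measure on $\R^d\times(0,\infty)$. Suppose that a.e.\ $\mu_t$ is the weight of an integral $k$-varifold with ordinary mean curvature $H(\cdot,t)$. Let $v,H\in L^2_{\rm loc}(\mu)$ be normal fields such that
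\[
\partial_t\mu+\Div(v\mu)=-D
\]
for a nonnegative Radon measure $D$. Then the density of the absolutely continuous part of $D$ satisfies
\[
\frac{\d D}{\d\mu}\le v\cdot H\qquad\mu\text{-a.e.}
\]
\end{theorem}

\begin{proof}
We follow a ball of radius $r$ for a time of order $Nr^2$, with $N$ large. Integrality will imply that the normalized mass in the ball drops by at most $Cr^2$, with $C$ independent of $N$.

After discarding a null set of times, we have, for $t_0<t$ and $\zeta\in C^1_c(\R^{d+1})$,
\begin{equation}\label{eq:two}
\int\zeta\dd\mu_t-\int\zeta\dd\mu_{t_0}=\int_{\R^d\times(t_0,t)}(\partial_t\zeta+v\cdot\nabla\zeta)\dd\mu-\int_{\R^d\times(t_0,t)}\zeta\dd D .
\end{equation}
Only the remaining times are considered below.

\smallskip
$\bullet$ \emph{Step 1: Choice of the point.} Let $\theta(x,t)$ be the $k$-density of $\mu_t$ at $x$, and let $\kappa=\d D/\d\mu$. By Lemma \ref{lem:Menne} and Lusin's theorem, $\mu$-almost all of space-time is covered by countably many compact sets $\Sigma$ with the following properties. The singular part of $D$ does not charge $\Sigma$. The functions $\theta$, $v$, $H$, $\kappa$ are defined and continuous on $\Sigma$, and $\theta$ is a positive integer there. Finally, there is $M$ such that, for $(x,t)\in\Sigma$ with tangent plane $\bar P$ and for $\rho\le1/M$,
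\begin{equation}\label{eq:good}
\int_{B_\rho(x)}\Big(1+|H|^2+\frac{|P-\bar P|^2}{\rho^2}+\frac{|\bar P^\perp(x'-x)|^2}{\rho^4}\Big)\dd\mu_t(x')\le M\rho^k .
\end{equation}

Let $Q_\rho$ denote parabolic cylinders $B_\rho(x)\times(t-\rho^2,t+\rho^2)$. By \eqref{eq:good}, $\mu(\Sigma\cap Q_\rho)\le C\rho^{k+2}$ for all small cylinders. Hence $\mu\res\Sigma$ is absolutely continuous with respect to the $(k+2)$-dimensional Hausdorff measure of the parabolic metric. We apply the density theorem \cite[2.10.19(4)]{Federer} in this metric. For the cylinders centred at $\mu$-a.e.\ point of $\Sigma$, it gives
\begin{equation}\label{eq:dens}
\int_{Q_\rho\setminus\Sigma}(1+|v|^2+|H|^2)\dd\mu+D(Q_\rho\setminus\Sigma)=o(\rho^{k+2}).
\end{equation}
Fix such a point, translate it to the origin, and mark the values there with the index $0$. Then $\mu(Q_\rho)=O(\rho^{k+2})$ and, by continuity on $\Sigma$,
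\begin{equation}\label{eq:leb}
\int_{Q_\rho}\big(|v-v_0|^2+|H-H_0|^2\big)\dd\mu+|D-\kappa_0\mu|(Q_\rho)=o(\rho^{k+2}).
\end{equation}

We now fix $N\ge1$ and let $r\to0$. The constants $c$ and $C$ may depend on the point but \emph{not on $N$}. The terms $o(\cdot)$ and the required smallness of $r$ may depend on $N$.

\smallskip
$\bullet$ \emph{Step 2: Height and tilt.} Put $y=x-tv_0$ and let $0<t<Nr^2$. If $\zeta$ depends only on $y$, then $\partial_t\zeta+v\cdot\nabla\zeta=(v-v_0)\cdot\nabla\zeta$. For each $\eta\in C^1_c(\R^d)$, \eqref{eq:two} and \eqref{eq:leb} therefore give, uniformly in $t$,
\begin{equation}\label{eq:mass}
\int\eta(y/r)\dd\mu_t=\int\eta(x/r)\dd\mu_0+o(r^k).
\end{equation}
In particular, $\mu_t(\{|y|<r/2\})\ge cr^k$ and $\mu_t(\{|y|<4r\})\le Cr^k$.

Let $\eta$ be a cutoff function between $\{|y|\le3r\}$ and $\{|y|<4r\}$, and set $\zeta=|P_0^\perp y|^2\eta^2$. Then $|\nabla\zeta|\le C\sqrt\zeta$. Let $A$ be the essential supremum of $\int\zeta\dd\mu_t$ over $0<t<Nr^2$, which is finite. From \eqref{eq:two}, \eqref{eq:good}, \eqref{eq:leb}, and $D\ge0$ we get
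\[
A\le Cr^{k+4}+C(ANr^2)^{1/2}\,o\big(r^{(k+2)/2}\big).
\]
It follows that, for a.e.\ $t$,
\begin{equation}\label{eq:height}
\int_{|y|<3r}|P_0^\perp y|^2\dd\mu_t\le Cr^{k+4}.
\end{equation}

Set $\omega(t)=1+r^{-k}\int_{|y|<3r}|H|^2\dd\mu_t$. By \eqref{eq:leb} and \eqref{eq:mass}, the mean of $\omega$ over $(0,Nr^2)$ is at most $C$. We test the first variation of $\mu_t$ with $\tilde\eta^2P_0^\perp y$, where $\tilde\eta$ is a cutoff function between the radii $2r$ and $3r$. Since $P:P_0^\perp=\frac12|P-P_0|^2$, Young's inequality and \eqref{eq:height} give
\begin{equation}\label{eq:tilt}
\int_{|y|<2r}\big(r^2|P-P_0|^2+|P^\perp y|^2\big)\dd\mu_t\le C\omega(t)\,r^{k+4}.
\end{equation}

\smallskip
$\bullet$ \emph{Step 3: Mass at the endpoints.} Let $\phi(s)=c(1-s)_+^3$, normalized by $\int_{\R^k}\phi(|x|^2)\dd x=1$. Write $w=x'-x$ and
\[
\Theta_t(x,\rho)=\rho^{-k}\int\phi\big(|w|^2/\rho^2\big)\dd\mu_t(x').
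\]
We test the first variation with $\phi\,w$, and with $\phi\,a$ for a constant vector $a$. As $H$ is normal, the results are
\begin{align}
\partial_\rho\Theta_t&=\rho^{-k-1}\int\big(\phi\,H-2\rho^{-2}\phi'\,P^\perp w\big)\cdot P^\perp w\dd\mu_t,\label{eq:mono}\\
a\cdot\nabla_x\Theta_t&=\rho^{-k}\int\big(\phi\,H-2\rho^{-2}\phi'\,P^\perp w\big)\cdot P^\perp a\dd\mu_t .\label{eq:shift}
\end{align}
For $(x,t)\in\Sigma$, \eqref{eq:good} and \eqref{eq:mono} imply $|\partial_\rho\Theta_t|\le C\rho$. Since $\Theta_t(x,0+)=\theta(x,t)$,
\begin{equation}\label{eq:Theta}
|\Theta_t(x,r)-\theta(x,t)|\le Cr^2\qquad\text{on }\Sigma .
\end{equation}

By \eqref{eq:dens}, \eqref{eq:mass}, and Chebyshev's inequality, there is $\tau\in(Nr^2/2,Nr^2)$ such that $\omega(\tau)\le C$, the estimates of Step 2 hold at time $\tau$, and
\[
\mu_\tau\big(\{x:|y|<r,\ (x,\tau)\in\Sigma\}\big)\ge cr^k .
\]
By \eqref{eq:height}, this set contains a point $x_1=\tau v_0+a$ with $|a|<r$ and $|P_0^\perp a|\le Cr^2$. As $\theta$ is continuous and integer-valued on $\Sigma$, we have $\theta(x_1,\tau)=\theta_0$.

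Now $|P^\perp a|\le Cr^2+r|P-P_0|$. By \eqref{eq:tilt}, the integrals of $|P^\perp a|^2$ and of $|P^\perp(y-sa)|^2$, $0\le s\le1$, over $\{|y|<2r\}$ at time $\tau$ are at most $Cr^{k+4}$. Integrating \eqref{eq:shift} along the segment from $\tau v_0$ to $x_1$, we obtain $|\Theta_\tau(\tau v_0,r)-\Theta_\tau(x_1,r)|\le Cr^2$. Together with \eqref{eq:Theta}, this yields
\begin{equation}\label{eq:drop}
\Theta_0(0,r)-\Theta_\tau(\tau v_0,r)\le Cr^2 .
\end{equation}

\smallskip
$\bullet$ \emph{Step 4: Conclusion.} Take $\zeta=\phi(|y|^2/r^2)$ in \eqref{eq:two}, between the times $0$ and $\tau$. Since $Pv=0$,
\[
(v-v_0)\cdot\nabla\zeta=(v-v_0)\cdot P^\perp\nabla\zeta-P:\nabla(\zeta v_0).
\]
We have $|P^\perp\nabla\zeta|\le Cr^{-2}|P^\perp y|$. By \eqref{eq:leb} and \eqref{eq:tilt}, the space-time integral of the first term is $o(r^{k+2})$. The integral of the second term is $\int\zeta\,H\cdot v_0\dd\mu$. From \eqref{eq:leb} and \eqref{eq:drop} we conclude that
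\[
(\kappa_0-v_0\cdot H_0)\int_0^\tau\!\!\int\zeta\dd\mu_t\dd t\le Cr^{k+2}+o(r^{k+2}).
\]
By \eqref{eq:mass}, the integral on the left is at least $cNr^{k+2}$. Hence $\kappa_0-v_0\cdot H_0\le C/N$, and $N$ is arbitrary.
\end{proof}

\subsection{Identification of the nonlinearity}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}.(iv)}]
If $\psi(P,\cdot)$ is quadratic, the relation $\xi_\eps=\d_2\psi(P,v_\eps)$ is linear in $v_\eps$ with coefficients continuous in $P$. It therefore passes to the limit.

If $\Phi\equiv1$, then $B^Tv=Pv=0$, and \eqref{eq:balance} states that $\partial_t\mu+\Div(v\mu)=-D$. By \eqref{eq:lsc} and Theorem \ref{thm:chain},
\[
\psi(P,v)+\psi^*(P,H)\le\frac{\d D}{\d\mu}\le v\cdot H\qquad\mu\text{-a.e.}
\]
This is the equality case of the Fenchel inequality, so $H=\d_2\psi(P,v)$.
\end{proof}

\section{Applications}\label{sec:appl}

We spell out two existence results. In both, $T_0$ is any integer rectifiable $k$-cycle of finite mass in $\R^d$. We say that a flow \emph{starts from} $T_0$ if it satisfies \eqref{eq:global} and carries a current as in Theorem \ref{thm:main}.(ii). The inequalities hold in the sense of distributions in time, for all nonnegative $\zeta\in C^1_c(\R^d)$.

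\begin{theorem}[Anisotropic Brakke flows]
Let $\Phi$ satisfy {\rm(A1)}. Let $\mathsf M(P)$ be a symmetric, positive definite operator on $P^\perp$, of class $C^2$ in $P$. There is a global flow of integral $k$-varifolds starting from $T_0$, with $\Phi$-mean curvature $H\in L^2(\mu)$ and velocity $v=\mathsf M(P)H$, such that
\[
\frac{\d}{\d t}\int\zeta\,\Phi\dd\mu_t\le\int\big(\nabla\zeta\cdot(\Phi I-B^T)\mathsf MH-\zeta\,H\cdot\mathsf MH\big)\dd\mu_t .
\]
\end{theorem}

\begin{proof}
The function $\psi(P,v)=\frac12P^\perp v\cdot\mathsf M(P)^{-1}P^\perp v$ is quadratic and satisfies (A2). Apply Theorem \ref{thm:main}.
\end{proof}

For $k=1$ and $d=3$, this covers line-tension models of dislocation loops with a strictly convex line energy and an orientation-dependent drag tensor.

\begin{theorem}[Brakke flows with nonlinear mobility]
Let $\beta\in C^1([0,\infty))$ be nondecreasing, with $\beta(0)=0$, $\beta'$ bounded, and $\beta(s)\ge cs$. There is a global flow of integral $k$-varifolds starting from $T_0$ whose mean curvature and velocity satisfy
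\[
\beta(|v|)\frac v{|v|}=H\quad\mu\text{-a.e.},\qquad\frac{\d}{\d t}\int\zeta\dd\mu_t\le\int(\nabla\zeta-\zeta H)\cdot v\dd\mu_t ,
\]
where $\beta(|v|)v/|v|$ is read as $0$ for $v=0$.
\end{theorem}

\begin{proof}
The function $\psi_0(v)=\int_0^{|v|}\beta$ is convex and of class $C^2$, with bounded Hessian. Apply Theorem \ref{thm:main} with $\Phi\equiv1$ and $\psi(P,v)=\psi_0(P^\perp v)$.
\end{proof}

Theorem \ref{thm:chain} also applies, with $v=H$, to every classical integral Brakke flow, since $H$ is normal by \cite[Ch.~5]{Brakke}. It shows that the defect in Brakke's inequality is always a measure singular with respect to $\mu_t\otimes\d t$.

\appendix

\section{A Michael--Simon inequality in the dual of $C^1$}

The first variation of $S_\eps$ is controlled only up to errors in the dual of $C^1$. We therefore need the following form of the inequalities in \cite{FT,DGPR}.

\begin{theorem}\label{thm:MS}
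Let $1\le m<n$, and let $\mathcal K\subset\R^{n\times n}$ be a compact convex set of matrices of rank at least $m$. Let $M\subset\R^n$ be a countably $m$-rectifiable Borel set with $\HH^m(M)<\infty$. Let $\nu\ll\HH^m\res M$ be a finite measure with compact support, and let $A:\R^n\to\mathcal K$ be a Borel map. Then
\[
\nu(\R^n)\le C\sup\Big\{\int A:\nabla Y\dd\nu\ :\ Y\in C^1_c(\R^n;\R^n),\ |\nabla Y|\le1,\ |Y|\le\HH^m(M)^{1/m}\Big\},
\]
where $C$ depends only on $\mathcal K$, $m$, and $n$.
\end{theorem}

\begin{proof}
By normalization and dilation, we may assume that $\nu(\R^n)=1$ and $\HH^m(M)=\delta$, for a small constant $\delta$. If the supremum is at most $\delta^{1+1/m}$, then
\[
\Big|\int A:\nabla Y\dd\nu\Big|\le\delta\|Y\|_{C^1}\qquad\forall Y\in C^1_c(\R^n;\R^n).
\]
We show that this is impossible if $\delta$ is small in terms of $\mathcal K$, $m$, and $n$.

\smallskip
$\bullet$ \emph{Step 1: Heat flow.} The Hahn--Banach theorem and a cutoff give compactly supported measures $X_0$ and $X_1$, of mass at most $C\delta$, with $\Div(A\nu-X_1)=X_0$. Put $\hat\nu=\nu+|X_0|+|X_1|$ and write $A\nu-X_1=\hat A\hat\nu$. Then
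\begin{equation}\label{eq:A1}
|\hat A|\le C,\qquad\int\dist^2(\hat A,\mathcal K)\dd\hat\nu\le C\delta .
\end{equation}
With $\Gamma_s(x)=(4\pi s)^{-n/2}e^{-|x|^2/4s}$, set
\[
\rho=\Gamma_s*\hat\nu,\qquad A_s=\Gamma_s*(\hat A\hat\nu)/\rho .
\]
All measures have compact support. The integrands below thus have Gaussian decay in $x$, which justifies the integrations by parts.

If $\rho Z$ solves the heat equation, then
\begin{equation}\label{eq:A2}
\frac{\d}{\d s}\int\rho\,\Psi(Z)=-\int\rho\,D^2\Psi(Z)(\nabla Z,\nabla Z)
\end{equation}
for the functions $\Psi$ used below. We take $Z=A_s$ and $\Psi=|\cdot|^2$. We also note that $|\Div(\rho A_s)|\le\rho$. This gives
\begin{equation}\label{eq:A3}
\int_0^1\!\!\int\rho|\nabla A_s|^2\le C,\qquad|A_s\nabla\log\rho|\le1+C|\nabla A_s| .
\end{equation}

Near each $A^0\in\mathcal K$, let $\Pi(A')$ be the spectral projection of $A'^TA'$ that continues the projection onto $\ker A^0$. It is smooth in $A'$, has rank at most $n-m$, and satisfies $|(I-\Pi(A'))w|\le C|A'w|$. Finitely many such neighbourhoods, with projections $\Pi_i$, $i\ge1$, cover $\{\dist(\cdot,\mathcal K)\le2c_0\}$ for some $c_0>0$. We add the open set $\{\dist(\cdot,\mathcal K)>2c_0\}$, with $\Pi_0=0$, and fix a subordinate smooth partition of unity $\eta_i$. From now on, $\eta_i$ and $\Pi_i$ are evaluated at $A_s(x)$. Set
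\[
d_s=\dist(A_s,\mathcal K),\qquad b=(d_s-c_0)_+ .
\]
On the support of each $\eta_i$,
\begin{equation}\label{eq:A4}
|(I-\Pi_i)w|\le C\big(|A_sw|+b|w|\big)\qquad\forall w\in\R^n .
\end{equation}

\smallskip
$\bullet$ \emph{Step 2: A good part of the measure.} Let $\mathsf X_s$ be the Brownian motion with generator $\Delta$ and initial law $\hat\nu/\hat\nu(\R^n)$. Then $A_s(\mathsf X_s)$ is the conditional expectation of $\hat A(\mathsf X_0)$ given $(\mathsf X_r)_{r\ge s}$. As $\mathcal K$ is convex, the inequalities of Jensen and Doob, together with \eqref{eq:A1}, give
\[
\mathbb E\sup_{0<s\le1}d_s(\mathsf X_s)^2\le C\delta .
\]
Moreover, $(\Gamma_s*d_s)(\mathsf X_0)=\mathbb E[d_s(\mathsf X_s)\mid\mathsf X_0]$. For small $\delta$ we can therefore find a compact set $\Sigma\subset M$, contained in finitely many compact pieces of $m$-dimensional $C^1$ submanifolds, such that
\begin{equation}\label{eq:A5}
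a:=\nu(\Sigma)\ge\tfrac12,\qquad\Gamma_s*d_s\le c_0\ \text{ on $\Sigma$, for all }0<s\le1 .
\end{equation}

Set $\gamma=\Gamma_s*(\nu\res\Sigma)\le\rho$ and $\ell=\log\gamma$. The matrix $D^2\ell+I/(2s)$ is a positive multiple of a covariance matrix. Hence
\begin{equation}\label{eq:A6}
D^2\ell\ge-I/(2s).
\end{equation}
We claim that the function $q=|\nabla A_s|+|A_s\nabla\ell|+b|\nabla\ell|$ satisfies
\begin{equation}\label{eq:A7}
\int_0^1\!\!\int\gamma q^2\le C .
\end{equation}

The first summand is covered by \eqref{eq:A3}. For the second, apply \eqref{eq:A2} to $Z=\gamma/\rho\in(0,1]$ and $\Psi(Z)=Z\log Z$. This gives $\int_0^1\!\int\gamma|\nabla\ell-\nabla\log\rho|^2\le C$, and \eqref{eq:A3} applies again.

For the third summand, let $y\in\Sigma$. The Gaussian Poincar\'e inequality and \eqref{eq:A5} give
\[
(\Gamma_s*b^2)(y)\le2s\,(\Gamma_s*|\nabla d_s|^2)(y).
\]
Integration in $y$ yields $\int\gamma b^2\le2s\int\gamma|\nabla A_s|^2$. By \eqref{eq:A6},
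\begin{align*}
\int\gamma b^2|\nabla\ell|^2&=-\int\gamma b^2\Delta\ell-2\int\gamma b\,\nabla b\cdot\nabla\ell\\
&\le\frac n{2s}\int\gamma b^2+\frac12\int\gamma b^2|\nabla\ell|^2+2\int\gamma|\nabla A_s|^2 .
\end{align*}
Thus $\int\gamma b^2|\nabla\ell|^2\le(2n+4)\int\gamma|\nabla A_s|^2$, and \eqref{eq:A7} is proved.

\smallskip
$\bullet$ \emph{Step 3: Fisher information.} By \eqref{eq:A4} and an integration by parts,
\begin{align*}
\int\gamma|\nabla\ell|^2&\le\sum_i\int\eta_i\,\Pi_i\nabla\ell\cdot\nabla\gamma+C\int\gamma q^2\\
&=-\sum_i\int\gamma\big(\eta_i\Pi_i:D^2\ell+\nabla\eta_i\cdot\Pi_i\nabla\ell+\eta_i\Div\Pi_i\cdot\nabla\ell\big)+C\int\gamma q^2 .
\end{align*}
By \eqref{eq:A6}, the first term contributes at most $a(n-m)/(2s)$. In the second term we may replace $\Pi_i$ by $\Pi_i-I$, because $\sum_i\nabla\eta_i=0$. It is then bounded by $C\int\gamma q^2$.

For the third term we drop the index $i$ and introduce the reflection $R=2\Pi-I$. We have
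\[
\Div\Pi=2(I-\Pi)\Div\Pi+\tfrac12R\Div R .
\]
By \eqref{eq:A4}, the first part contributes at most $C\int\gamma q^2$. To treat the second, apply $\partial_j\partial_l$ to the identity $R_{jr}R_{rl}=\delta_{jl}$, summing over repeated indices. As $R$ is symmetric, this shows that $|R_{jr}\partial_j\partial_lR_{rl}|\le C|\nabla R|^2$. Hence $|\Div(\eta R\Div R)|\le C|\nabla A_s|^2$, and
\[
\Big|\int\eta\,R\Div R\cdot\nabla\gamma\Big|\le C\int\gamma q^2 .
\]
Altogether,
\begin{equation}\label{eq:A8}
-\frac{\d}{\d s}\int\gamma\log\gamma=\int\gamma|\nabla\ell|^2\le\frac{a(n-m)}{2s}+C\int\gamma q^2 .
\end{equation}

\smallskip
$\bullet$ \emph{Step 4: Entropy.} At $s=1$ we have $\gamma\le1$. By \eqref{eq:A7} and \eqref{eq:A8},
\[
\int\gamma\log\gamma\le\frac{a(n-m)}2\log\frac1s+C\qquad\text{for }0<s\le1 .
\]
On the other hand, the Minkowski content of $\Sigma$ equals $\HH^m(\Sigma)\le\delta$, see \cite[3.2.39]{Federer}. For small $s$, the function $g_s=\exp(-\dist^2(\cdot,\Sigma)/s)$ therefore satisfies $\int g_s\le C\delta s^{(n-m)/2}$. Also, $\int\gamma\log g_s\ge-2na$. Jensen's inequality now gives
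\[
\int\gamma\log\gamma\ge a\log\frac a{\int g_s}+\int\gamma\log g_s\ge\frac{a(n-m)}2\log\frac1s+a\log\frac1\delta-C .
\]
The two bounds imply $\log(1/\delta)\le C$, which is false for small $\delta$.
\end{proof}

\end{document}
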